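\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\reals}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\inner}[1]{\langle #1\rangle}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bA}{\boldsymbol{A}}
\newcommand{\bE}{\boldsymbol{E}}
\newcommand{\bP}{\boldsymbol{P}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\sh}{\mathrm{sh}}
\DeclareMathOperator{\sgn}{sgn}

\title{A Borel Graph of Bounded Degree with No Borel Unfriendly Partition}
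\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A partition of a graph into two sides is unfriendly if every vertex has at least half of its neighbors on the opposite side. Local search finds such a partition in a finite graph, and compactness extends the conclusion to locally finite graphs. Thomas asked whether the partition can be chosen Borel when the graph is Borel. A locally finite counterexample was found recently, which leaves the question for graphs of bounded degree. In this paper, we answer that question in the negative. More specifically, we construct a hyperfinite Borel graph of bounded degree that has no Borel, and even no Baire measurable, unfriendly partition. The same graph has no measurable unfriendly partition for a quasi-invariant probability measure whose cocycle is bounded along edges. We treat unfriendly partitions as fixed points of block-coordinate maximization, and we design a low-rank cost matrix whose approximate fixed points carry one bit through arbitrarily many sparse layers. As a further consequence, randomized distributed algorithms need $\Omega(\log N)$ rounds to find a locally optimal cut in $N$-vertex graphs of bounded degree.
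\end{abstract}

\section{Introduction}

Many objects in combinatorics are shown to exist by improving a candidate until no local improvement is left. Locally optimal cuts are a basic example. Given a locally finite graph with vertex set $V$, the problem reads
\begin{align}\label{eq:unfriendly}\tag{UNF}
  \text{find} ~&~ \sigma : V \to \{-1,1\} \\
  \text{subject to} ~&~ \sigma_v \sum_{v' \sim v} \sigma_{v'} \leq 0, \text{ for } v \in V. \nonumber
\end{align}
A solution is called an \emph{unfriendly partition}, and $\sigma$ is \emph{unfriendly at $v$} if the constraint at $v$ holds. In a finite graph, changing the sign of a violating vertex enlarges the cut, so a solution exists. Compactness then gives one in every locally finite graph (see \cite{AMP90}).

Compactness says nothing about how complicated the solution must be. Suppose that the graph is \emph{Borel}, i.e., $V$ is a standard Borel space and adjacency is a Borel subset of $V\times V$. Thomas asked whether \eqref{eq:unfriendly} then has a Borel solution (see \cite{CMU20,CT21,PG26}). Conley and Tamuz \cite{CT21} proved that it does if the graph has bounded degree and subexponential growth. Pelayo-G\'omez \cite{PG26} recently showed that local finiteness alone is not enough. Between these two results lies the case of general graphs of bounded degree, which is the usual setting of descriptive combinatorics and of distributed graph algorithms.

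A degree bound makes counterexamples hard to build. When degrees may grow, a large set of vertices can be forced to act as a single spin by giving its members a common neighborhood. When degrees are bounded, large sets can only be joined sparsely. They may then split almost evenly between the two sides and pass no information on. We overcome this with low-rank interactions inside these sets. Our measure of stationarity, which also appears in the analysis of block-coordinate maximization by Erdogdu, Ozdaglar, Parrilo and Vanli \cite{EOPV18}, can be averaged over large sets of vertices, which lets us replace \eqref{eq:unfriendly} by a low-rank problem on a sphere whose stationary points we can control. Our results are the following:

\begin{itemize}[leftmargin=1cm]
\item We construct a Borel graph of bounded degree with no Borel unfriendly partition (Theorem~\ref{thm:main}). The graph is hyperfinite, and it has no Baire measurable solution either.

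\item We show that this graph has no measurable solution for a quasi-invariant probability measure whose Radon--Nikodym cocycle is bounded along edges.

\item We prove that a randomized distributed algorithm needs $\Omega(\log N)$ rounds to solve \eqref{eq:unfriendly} on $N$-vertex graphs of bounded degree (Corollary~\ref{cor:local}).
\end{itemize}

\subsection{Related Work}
Unfriendly partitions of infinite graphs were studied by Aharoni, Milner and Prikry \cite{AMP90} and by Shelah and Milner \cite{SM90}, who found uncountable graphs that have none. In the definable setting, Conley and Tamuz \cite{CT21} obtained solutions almost everywhere for graphs of finite average degree that preserve a probability measure. They extended this to quasi-invariant measures whose cocycle along edges is sufficiently close to $1$ in terms of the maximum degree, and they proved the Borel result quoted above. Theorem~\ref{thm:main} shows that their growth assumption cannot be dropped, and that their cocycle assumption cannot be relaxed to boundedness.

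The work closest to ours is \cite{PG26}. It gives a locally finite Borel graph, with no bound on the degrees, in which every unfriendly partition is a proper two-coloring and none is Borel. It also has positive results for maximum degree at most four, where only certain trees remain untreated. We share its general plan of forcing a parity that no Borel function can compute, a classical kind of obstruction (cf.\ \cite{KST99}). What is new here is a way of forcing the parity with bounded degrees.

In distributed computing, the lower bounds that we know of for locally optimal cuts in bounded degree are $\Omega(\log N)$ rounds for deterministic algorithms and $\Omega(\log\log N)$ rounds for randomized ones \cite{BHL19}. A polylogarithmic upper bound appears in \cite{BBD25}. Corollary~\ref{cor:local} improves the randomized lower bound exponentially.

Several ingredients of the construction come from other areas. The ascent gap of Section~\ref{sec:gap} also appears in \cite{EOPV18}, where it yields convergence rates for the factorization of Burer and Monteiro \cite{BM03}. Low-rank interactions between binary spins go back to Hopfield \cite{Hop82}. A small linear term can remove almost all critical points of a quadratic form on a sphere, an effect that Fyodorov and Le Doussal \cite{FLD14} call topology trivialization. A lattice Gaussian plus a little noise is very nearly Gaussian, which is the smoothing effect used by Micciancio and Regev \cite{MR07}. Lemma~\ref{lem:sparse} is a variant of a standard cut-norm estimate (see, e.g., \cite{GV16}).

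\subsection{Notations and Preliminaries}
Graphs are simple and undirected. We write $\norm{\cdot}$ for the Euclidean norm and $\norm{\cdot}_1$ for the $\ell_1$-norm of a vector. The standard normal density and distribution function are $\varphi$ and $\Phi$, and $Z$ is a standard normal variable independent of everything else. The construction has one small parameter $\delta$, the reciprocal of an odd integer. Constants hidden by $\cO(\cdot)$ are absolute, and inequalities are asserted for all sufficiently small $\delta$. A Borel graph is \emph{hyperfinite} if it is an increasing union of Borel graphs with finite components.

Section~\ref{sec:gap} introduces the ascent gap. Section~\ref{sec:layer} analyzes a continuous model of one layer of vertices, and then of a chain of layers. Section~\ref{sec:graph} builds the graph and states the main results, and Section~\ref{sec:conclusion} lists what remains open. The proofs are in the appendices.

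\section{Block-Coordinate Maximization and the Ascent Gap}\label{sec:gap}
Block-coordinate maximization (BCM) increases $\sum_{v,v'} A_{vv'}\inner{\sigma_v,\sigma_{v'}}$ over unit vectors $\sigma_v \in \reals^r$, one vector at a time. It replaces $\sigma_v$ by the unit vector in the direction of the \emph{field} $g_v=\sum_{v'\neq v}A_{vv'}\sigma_{v'}$. The analysis in \cite{EOPV18} rests on the fact that this step gains exactly $2(\norm{g_v}-\inner{\sigma_v,g_v})$. We take $r=1$ and let $\bA$ be minus the adjacency matrix, so that $g_v=-\sum_{v'\sim v}\sigma_{v'}$. Define the \emph{ascent gap}
\begin{equation*}
  \Gamma(x,g) = |g|-xg = |g|\,|x-\sgn g|, \qquad x\in[-1,1],\ g\in\reals.
\end{equation*}
Then $\sigma$ is unfriendly at $v$ if and only if $\Gamma(\sigma_v,g_v)=0$.

The gap is $2$-Lipschitz and positively homogeneous in $g$. Hence, if $\sigma$ is unfriendly at every vertex of a finite set $\cX$, then for any $d>0$ and any numbers $\hat g_v$,
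\begin{equation}\label{eq:average}
  \sum_{v\in\cX}\Gamma(\sigma_v,\hat g_v) \leq 2\sum_{v\in\cX}\left|\frac{g_v}{d}-\hat g_v\right|.
\end{equation}
The gap is also affine in $x$. On any part of $\cX$ where $\hat g$ is constant, we may therefore replace the spins on the left-hand side by their mean. Thus, exact fixed points on a graph give approximate fixed points of any smaller model that predicts the fields well on average. The next lemma supplies such graphs, with degrees that do not depend on the number of vertices.

\begin{lemma}\label{lem:sparse}
Let $\bP\in[0,1]^{n\times n}$ be symmetric with row sums at most $\Lambda$, where $\Lambda\geq1$. Then there is a graph on $n$ vertices with maximum degree at most $2\Lambda$, and with edges only where $\bP$ is positive, whose adjacency matrix $\bE$ satisfies
\begin{equation*}
  \norm{(\bE-\bP)\sigma}_1 \leq 15\, n\sqrt{\Lambda}, \quad \text{for all } \sigma\in\{-1,1\}^n.
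\end{equation*}
\end{lemma}

\section{Stationary Points of a Low-Rank Layer}\label{sec:layer}
Our graphs consist of layers whose sizes grow by a factor $1/\eps$, with consecutive layers joined sparsely. Informally, if there were no edges inside the layers, the mean spins could decay geometrically with changing signs, and the spin of the first layer would be forgotten. We design the edges inside a layer so that a small nonzero mean can be sustained only by an external field of the same sign and of a definite size. This stops the decay.

\subsection{Geometry of the Problem}
We fix the parameters
\begin{gather*}
  J=\delta^{21},\quad \eps=\delta^{41},\quad U=\delta^{77},\quad \alpha=\delta^{78},\quad \kappa=\delta^{80},\quad \eta=\delta^{81},\\
  \beta=8\delta^{109},\quad \omega=\delta^{190},\quad D=\alpha/\omega=\delta^{-112},\quad \nu=\delta^{500},\quad \tau=\nu^5,
\end{gather*}
and set $\lambda_j=j\omega$ for $0\leq j\leq D$. A \emph{type} is a random pair $t=(a,w)$ with independent components. The vector $w=(w_0,\dots,w_D)$ is standard normal. The scalar $a$ takes values in the shifted lattice $\delta(\mathbb{Z}+\frac12)$, with probabilities proportional to $\varphi(a)$. Thus $a$ is symmetric, $|a|\geq\delta/2$, $\E|a|\leq1$ and $\E a^2\leq2$. Let $\Omega$ be the probability space of types. Two types repel each other with strength $J-W(t,t')$, where
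\begin{equation*}
  W(t,t') = \alpha aa' + \sum_{j=0}^D\lambda_jw_jw_j' + \kappa(a+a') + \beta\sum_{j=0}^D(w_j+w_j').
\end{equation*}

\begin{definition}[Stationary Profile]
A measurable function $x:\Omega\to[-1,1]$ is a stationary profile under the external field $h\in\reals$ if
\begin{equation*}
  \E\,\Gamma(x(t),g(t))\leq\tau, \quad\text{where}\quad g(t)=h-\E_{t'}\big[(J-W(t,t'))\,x(t')\big].
\end{equation*}
\end{definition}

The field depends on $x$ only through the moments $y=\E x$, $z=\E[ax]$ and $X=\E[wx]$, which satisfy $|y|,|z|,\norm{X}\leq1$. Indeed, $g=H+\zeta a+\inner{\xi,w}$ with
\begin{equation}\label{eq:fields}
  H=h-Jy+\kappa z+\beta\sum_{j=0}^D X_j, \qquad \zeta=\alpha z+\kappa y, \qquad \xi_j=\lambda_jX_j+\beta y.
\end{equation}
The kernel $J-W$ takes negative values, which edges cannot represent, but it does so only rarely.

\begin{lemma}\label{lem:kernel}
There are an odd integer $Q$, a partition of $\Omega$ into cells $\Omega_1,\dots,\Omega_Q$ of equal probability, and a symmetric matrix $(K_{ij})\in[0,2J]^{Q\times Q}$ such that the kernel $K$ equal to $K_{ij}$ on $\Omega_i\times\Omega_j$ satisfies $\E_{t,t'}|K-(J-W)|\leq\tau/4$.
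\end{lemma}

\subsection{Response of a Single Layer}
The following theorem relates the mean of a stationary profile to its external field. It covers all stationary profiles, whether or not they are stable.

\begin{theorem}\label{thm:layer}
Let $x$ be a stationary profile under $h$, with mean $y$. Then,
\begin{align}
  y\geq-9/10 \quad&\Longrightarrow\quad h\geq Jy-\tfrac{J}{2}|y|-U, \label{eq:linear}\\
  y\geq\eta/2 \quad&\Longrightarrow\quad h\geq\eta. \label{eq:threshold}
\end{align}
Both implications also hold with $(y,h)$ replaced by $(-y,-h)$.
\end{theorem}

The essential statement is \eqref{eq:threshold}, and the idea behind it is as follows. Because $w$ is Gaussian, stationarity of the individual spins forces $\xi\approx\mu X$ for some $\mu\geq0$. This is the BCM fixed-point condition for a single vector on a sphere, and it reads $(\mu-\lambda_j)X_j\approx\beta y$. The $\lambda_j$ are so closely spaced that, for $y\geq\eta/2$, this has no bounded solution with $\mu\in[0,\alpha]$. If $h<\eta$, the only remaining possibility is that the field is dominated by $\zeta a$. But $a$ stays away from zero, so the profile is then almost exactly $\sgn a$, whose mean is zero.

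\subsection{Response of a Chain of Layers}
We now couple the layers. Each one feels the next layer with weight $1$ and the previous layer with weight $\eps$. No condition is imposed at the far end.

\begin{theorem}\label{thm:chain}
Let $L\geq2$, and let $y_0,\dots,y_{L+1}\in[-1,1]$ satisfy $y_0=1$ and $y_1\geq0$. Suppose that for each $1\leq k\leq L$, there is a stationary profile with mean $y_k$ under the field $h_k=y_{k+1}+\eps y_{k-1}$. Then $y_k\geq-2\eps$ for all $k\leq L+1$, and
\begin{equation}\label{eq:dichotomy}
  y_{L-2}\geq 9/10 \quad\text{or}\quad y_L\leq-\eta/2.
\end{equation}
\end{theorem}

The pairs $(y_{L-2},y_L)$ allowed by Theorem~\ref{thm:chain} are separated from their negatives by a distance that does not depend on $L$. The sign of $y_0$ can therefore be read at the far end of a chain of any length.

\section{Graphs Without Borel Unfriendly Partitions}\label{sec:graph}
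Fix $\delta$ small enough for the results above, and put $\theta=\eps^{100}$. Let $d\geq10^5\theta^{-6}$ be an odd multiple of the odd integer $Q/\eps$.

For $n\geq0$, let $L=L_n=402(n+1)$. The \emph{block} $B_n$ is a finite graph whose vertices are divided into \emph{classes}: a seed $V_0$, layers $V_1,\dots,V_L$, and readers $S,R_0,R_1$. Their sizes are
\begin{equation*}
  |V_k|=\eps^{1-k}d, \qquad |S|=\theta|V_{L-2}|, \qquad |R_0|=\theta|S|, \qquad |R_1|=\theta|R_0|.
\end{equation*}
Each layer $V_k$, $k\geq1$, is split into $Q$ equal cells $V_{k,1},\dots,V_{k,Q}$. For classes with $|\cX|\leq|\cY|$, an \emph{arc} $\cX\to\cY$ of weight $c\in\{1,2\}$ is a bipartite graph given by Lemma~\ref{lem:sparse}, with $\Lambda=2d$ and with $\bP$ equal to $cd/|\cY|$ between $\cX$ and $\cY$ and to zero elsewhere. The weight is $1$ unless stated otherwise. The edge set of $B_n$ is the union of the following \emph{pieces}:
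\begin{itemize}[leftmargin=1cm]
\item The complete bipartite graph between $V_0$ and $V_1$, and arcs $V_k\to V_{k+1}$ for $1\leq k<L$.
\item For $1\leq k\leq L$, a graph on $V_k$ given by Lemma~\ref{lem:sparse}, with $\Lambda=2d$ and with $\bP$ equal to $K_{ij}d/|V_k|$ on $V_{k,i}\times V_{k,j}$.
\item Arcs $S\to V_L$, $R_0\to S$ and $R_1\to R_0$, and an arc $R_0\to V_{L-2}$ of weight $2$.
\end{itemize}
For $i\in\{0,1\}$, we also fix an arc from the last layer of $B_n$ to the class $R_i$ of $B_{n+1}$, and call it the \emph{link of kind $i$}. By the choice of $L_n$, that layer has exactly $\theta$ times as many vertices as the class $R_1$ of $B_{n+1}$.

An \emph{assembly} is a disjoint union of copies of blocks together with links, such that each copy sends at most one link and each class $R_i$ receives at most one. The sender is the \emph{child} and the receiver is its \emph{parent}. Counting links as pieces, every class meets at most four pieces, so an assembly has maximum degree at most $16d$. The next theorem says that each block stores a bit and imposes it on its children.

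\begin{theorem}\label{thm:transfer}
Let $\sigma$ assign signs to the vertices of an assembly. If $\sigma$ is unfriendly at every vertex of a block $B$, then it takes a constant value $b(B)$ on the seed of $B$. If $B$ sends a link of kind $i$ to a block $B'$, and $\sigma$ is also unfriendly at every vertex of $B'$, then
\begin{equation*}
  b(B)=(-1)^i\,b(B').
\end{equation*}
\end{theorem}

We now arrange the blocks along binary trees. Write $\bi=(i_0,i_1,\dots)$ for a point of $\{0,1\}^{\mathbb{N}}$ and $\sh(\bi)=(i_1,i_2,\dots)$ for its shift. Let $\cG$ be the assembly on the Polish space
\begin{equation*}
  V=\bigsqcup_{n\geq0} V(B_n)\times\{0,1\}^{\mathbb{N}}
\end{equation*}
in which the copy $B_n\times\{\bi\}$ sends a link of kind $i_0$ to the copy $B_{n+1}\times\{\sh(\bi)\}$. Let $\mathfrak{p}$ be the probability measure on $V$ whose restriction to $\{v\}\times\{0,1\}^{\mathbb{N}}$, for $v\in V(B_n)$, is $2^{-n-1}/|V(B_n)|$ times the fair coin measure. This is our main result.

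\begin{theorem}\label{thm:main}
The graph $\cG$ is a hyperfinite Borel graph of maximum degree at most $16d$, and it has no Borel unfriendly partition. Moreover:
\begin{enumerate}[label=(\roman*)]
\item No Baire measurable $\sigma:V\to\{-1,1\}$ is unfriendly at a comeager set of vertices.
\item The measure $\mathfrak{p}$ is quasi-invariant, its Radon--Nikodym cocycle is bounded along the edges of $\cG$, and no $\mathfrak{p}$-measurable $\sigma$ is unfriendly at $\mathfrak{p}$-almost every vertex.
\end{enumerate}
\end{theorem}

Finite assemblies give a lower bound in the LOCAL model of distributed computing. In this model the vertices have unique identifiers, know their number $N$, and exchange messages with their neighbors in synchronous rounds.

\begin{corollary}\label{cor:local}
Consider a randomized LOCAL algorithm that solves \eqref{eq:unfriendly} with probability greater than $1/2$ on every $N$-vertex graph of maximum degree at most $16d$. It must use $\Omega(\log N)$ rounds, even if the vertices share their randomness.
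\end{corollary}

\section{Conclusion}\label{sec:conclusion}
We showed that a bound on the degrees does not guarantee a Borel unfriendly partition, nor a Baire measurable or measurable one. The proof averages the ascent gap of BCM over large sets of vertices and analyzes the resulting low-rank problem. It also gives a logarithmic lower bound for randomized distributed algorithms. Our degree bound is an absolute constant, but it is enormous and we made no attempt to reduce it. The least degree for which a counterexample exists remains to be found. Our graph has many cycles, so it does not decide the question for forests.

\newpage
\appendix

\section{Proof of Lemma \ref{lem:sparse}}
Include each edge $vv'$, $v\neq v'$, independently with probability $P_{vv'}$, and let $\bE_0$ be the adjacency matrix. For fixed $\sigma,\sigma'\in\{-1,1\}^n$, the quantity $\inner{\sigma',(\bE_0-\E\bE_0)\sigma}$ is a sum of independent centered terms bounded by $2$, with total variance at most $2n\Lambda$. By Bernstein's inequality, it exceeds $6n\sqrt\Lambda$ with probability at most
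\begin{equation*}
  \exp\left(-\frac{36n^2\Lambda}{4n\Lambda+8n\sqrt\Lambda}\right)\leq e^{-3n}.
\end{equation*}
We have $4^ne^{-3n}<1/2$, and the diagonal of $\bP$ contributes at most $n$. So with probability greater than $1/2$, we have $\norm{(\bE_0-\bP)\sigma}_1\leq7n\sqrt\Lambda$ for all $\sigma$.

Now delete every edge that meets a vertex of degree greater than $2\Lambda$. Such a vertex satisfies $\deg v\leq2(\deg v-\E\deg v)$, and $\E|\deg v-\E\deg v|\leq\sqrt\Lambda$ for every $v$. By Markov's inequality, at most $4n\sqrt\Lambda$ edges are deleted with probability at least $1/2$. Each deletion changes the $\ell_1$-norm by at most $2$, so any outcome in both events gives the required graph. \qed

\section{Proof of Lemma \ref{lem:kernel}}
Let $p=2500$, so that $\tau=\delta^p$. Given $w'$, the sum $\sum_j\lambda_jw_jw_j'$ is a centered Gaussian with variance at most $\alpha^2\norm{w'}^2$. Its $L^p$-norm is therefore $\cO(\alpha\sqrt D)=\cO(\delta J)$. The other terms of $W$ have $L^p$-norm $\cO(\alpha+\kappa+\beta\sqrt D)=\cO(\delta^{53})$. Let $K_0$ be $J-W$ truncated to $[0,2J]$. Then
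\begin{equation*}
  \E|K_0-(J-W)|=\E(|W|-J)_+\leq J^{1-p}\,\E|W|^p=\cO(J\delta^p)\leq\tau/8.
\end{equation*}
The space $\Omega$ is standard and has no atoms, so we may identify it with $[0,1]$ up to null sets. The averages of $K_0$ over the squares of the grid of mesh $3^{-m}$ converge to $K_0$ in $L^1$ as $m\to\infty$. Taking $Q=3^m$ with $m$ large proves the lemma. \qed

\section{A Comparison Lemma for the Lattice Variable}
If $a$ were Gaussian, integration by parts would give $\E[aF(a)]=\E F'(a)$. We need the following substitute.

\begin{lemma}\label{lem:lattice}
Let $\rho>0$ and $H,\zeta\in\reals$, and let $F(u)=\E\sgn(H+\zeta u+\rho Z)=2\Phi((H+\zeta u)/\rho)-1$.
\begin{enumerate}[label=(\alph*)]
\item If $|\zeta|\leq\rho$, then $\E[aF(a)]=\E F'(a)+\cO(\nu)$.
\item If $\zeta>\rho$ and $0\leq H\leq4\delta^2\zeta$, then $\E[aF(a)]\geq\E F'(a)$.
\end{enumerate}
\end{lemma}

\begin{proof}
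Sums over $a$ run over $\delta(\mathbb{Z}+\frac12)$.

(a) Let $\psi=(\varphi F)'$, so that $\E F'(a)-\E[aF(a)]=\sum_a\psi(a)/\sum_a\varphi(a)$. Since $|\zeta|\leq\rho$, each derivative of $F$ is bounded by a constant that depends only on its order. Hence the Fourier transform satisfies $|\hat\psi(k)|=\cO(|k|^{-500})$. Also, $\hat\psi(0)=0$. Poisson summation gives
\begin{equation*}
  \delta\sum_a\psi(a)=\sum_{n\neq0}(-1)^n\hat\psi(n/\delta)=\cO(\delta^{500}),
\end{equation*}
while $\delta\sum_a\varphi(a)\to1$ as $\delta\to0$.

(b) Put $s=(\zeta^2+\rho^2)^{1/2}$, $c=\zeta/s\geq1/\sqrt2$, $c'=\rho/s$ and $u_0=H/s\in[0,4\delta^2]$. Let $Y=ca+c'Z$. The identity $a^2+(u-ca)^2/c'^2=u^2+(a-cu)^2/c'^2$ shows that $Y$ has the even density
\begin{equation*}
  p(u)=\varphi(u)\,\Theta(cu), \quad\text{where}\quad \Theta(m)\propto\sum_a\varphi\left(\frac{a-m}{c'}\right).
\end{equation*}
Let $\chi=2p(u_0)/s$, which is twice the density of $H+\zeta a+\rho Z$ at zero. Then $\E F'(a)=\chi\zeta$ and $\E[Z\sgn(u_0+Y)]=\chi\rho$. Computing $s\,\E[Y\sgn(u_0+Y)]$ in two ways, we get
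\begin{equation*}
  \zeta\,\E[aF(a)]+\chi\rho^2=2s\int_{u_0}^\infty u\,p(u)\,du.
\end{equation*}
Let $Y'$ have the probability density $u\varphi(u)/\varphi(u_0)$ on $(u_0,\infty)$. Subtracting $\chi s^2=2s\,p(u_0)$ from both sides yields
\begin{equation}\label{eq:theta}
  \zeta\,\big(\E[aF(a)]-\E F'(a)\big)=2s\,\varphi(u_0)\,\big(\E\,\Theta(cY')-\Theta(cu_0)\big).
\end{equation}

Let $q=\exp(-2\pi^2c'^2/\delta^2)\in(0,1)$. Poisson summation and Jacobi's product formula \cite[\S21.3]{WW27} give, up to positive factors that do not depend on $m$,
\begin{equation*}
  \Theta(m)\propto1+2\sum_{n\geq1}(-1)^nq^{n^2}\cos\frac{2\pi nm}{\delta}
  \propto\prod_{n\geq1}\left((1-q^{2n-1})^2+4q^{2n-1}\sin^2\frac{\pi m}{\delta}\right).
\end{equation*}
Thus $\Theta(m)=\Psi(\sin^2(\pi m/\delta))$, where $\Psi$ is a power series with nonnegative coefficients. In particular, $\Psi$ is convex and nondecreasing on $[0,1]$.

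The density of $Y'$, extended by zero, is unimodal and bounded by $1$, so its total variation is at most $2$. Integration by parts gives $|\E\cos(2\pi cY'/\delta)|\leq\delta/(\pi c)$. Therefore,
\begin{equation*}
  \E\sin^2(\pi cY'/\delta)\geq1/4\geq(4\pi\delta)^2\geq\sin^2(\pi cu_0/\delta).
\end{equation*}
By Jensen's inequality, the right-hand side of \eqref{eq:theta} is nonnegative.
\end{proof}

\section{Proof of Theorem \ref{thm:layer}}
If $x$ is stationary under $h$, then $-x$ is stationary under $-h$. It therefore suffices to prove \eqref{eq:linear} and \eqref{eq:threshold}. With the notation of \eqref{eq:fields}, let
\begin{equation*}
  \rho=\norm{\xi}, \qquad s=(\zeta^2+\rho^2)^{1/2}, \qquad T=\zeta a+\inner{\xi,w}.
\end{equation*}
Then $g=H+T$. The variable $T$ has the same law as $\zeta a+\rho Z$, so it is symmetric and $\E T^2\leq2s^2$.

\paragraph{Step 1: The fixed-point condition on the sphere.}
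Suppose first that $\rho\geq\nu$. The density of $g$ is at most $1/(2\nu)$, so $\Prob(|g|\leq\nu^3)\leq\nu^2$. Stationarity gives
\begin{equation*}
  \E|x-\sgn g|\leq2\nu^2+\tau/\nu^3=3\nu^2,
\end{equation*}
and hence $\E(x-\sgn g)^2\leq6\nu^2$. Let $\bar y,\bar z,\bar X$ be the moments of $\sgn g$. The Cauchy--Schwarz and Bessel inequalities imply
\begin{equation}\label{eq:close}
  |y-\bar y|+|z-\bar z|+\norm{X-\bar X}=\cO(\nu).
\end{equation}
Integrating over $w$, we find
\begin{equation}\label{eq:chi}
  \bar X=\chi\xi, \quad\text{where}\quad \chi=\frac2\rho\,\E\,\varphi\left(\frac{H+\zeta a}{\rho}\right)>0.
\end{equation}
We set $\mu=1/\chi$ in this case, and $\mu=0$ if $\rho<\nu$. In both cases $\norm{\mu X-\xi}=\cO((1+\mu)\nu)$, so
\begin{equation}\label{eq:secular}
  (\mu-\lambda_j)X_j=\beta y+\cO((1+\mu)\nu), \quad\text{for } 0\leq j\leq D.
\end{equation}

\paragraph{Step 2: Locating the multiplier.}
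Suppose $\mu\leq\alpha+\omega$. Some $j$ satisfies $|\mu-\lambda_j|\leq\omega$. Since $|X_j|\leq1$, \eqref{eq:secular} gives $\beta|y|\leq2\omega$. As $\beta=8\omega/\eta$, we have shown that
\begin{equation}\label{eq:ladder}
  |y|\geq\eta/2 \quad\Longrightarrow\quad \mu>\alpha+\omega.
\end{equation}
Still assuming $\mu\leq\alpha+\omega$, we also get $|X_j|\leq\min\{1,3\omega/|\mu-\lambda_j|\}$ for every $j$, and so $\sum_j|X_j|=\cO(\log D)$.

Suppose instead that $\mu>\alpha+\omega$. Then $\mu-\lambda_j\geq(D-j+1)\omega$ and $(1+\mu)/(\mu-\lambda_j)\leq3/\omega$. By \eqref{eq:secular},
\begin{equation}\label{eq:Xj}
  |X_j|\leq\frac{\beta|y|}{\mu-\lambda_j}+\cO(\nu/\omega),
\end{equation}
and so $\sum_j|X_j|\leq1+\cO(\beta|y|\omega^{-1}\log D)$. Since $\beta=8\delta^{109}$ and $\beta^2/\omega=64\delta^{28}$, both cases give
\begin{equation}\label{eq:reaction}
  \beta\sum_j|X_j|\leq\eta+\delta J|y|.
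\end{equation}

\paragraph{Step 3: Proof of \eqref{eq:linear}.}
By \eqref{eq:fields},
\begin{equation}\label{eq:rho}
  |\zeta|\leq\alpha+\kappa \quad\text{and}\quad \rho\leq\alpha\norm{X}+\beta\sqrt{D+1}\,|y|,
\end{equation}
so $s\leq3\alpha+\delta J|y|$. Suppose $H<-10s-\alpha$. By Chebyshev's inequality and symmetry, $\Prob(g\geq-\alpha)\leq\Prob(T>10s)\leq1/100$. Where $g<-\alpha$, we have $\Gamma(x,g)\geq\alpha(1+x)$. It follows that $1+y\leq2/100+\tau/\alpha<1/10$.

Therefore, $y\geq-9/10$ implies $H\geq-10s-\alpha$. Together with \eqref{eq:fields} and \eqref{eq:reaction}, this gives
\begin{equation*}
  h-Jy\geq-10s-\alpha-\kappa-\eta-\delta J|y|\geq-33\alpha-11\delta J|y|\geq-U-\tfrac J2|y|.
\end{equation*}

\paragraph{Step 4: Setting up the proof of \eqref{eq:threshold}.}
If $y>4U/J$, then \eqref{eq:linear} gives $h\geq U\geq\eta$. We may thus assume, for a contradiction, that
\begin{equation*}
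  \eta/2\leq y\leq4U/J=4\delta^{56} \quad\text{and}\quad h<\eta.
\end{equation*}
By \eqref{eq:ladder}, we have $\mu>\alpha+\omega$. In particular $\rho\geq\nu$, so \eqref{eq:close} and \eqref{eq:chi} apply. Since $\bar y=\E\sgn(H+T)$ is positive and $T$ is symmetric, we have $H>0$ and
\begin{equation}\label{eq:ybar}
  \eta/4\leq\bar y=\Prob(|T|<H)\leq\delta.
\end{equation}
On the other hand, \eqref{eq:fields} and \eqref{eq:reaction} give $H<2\eta+\kappa z$. Consequently,
\begin{equation}\label{eq:Hz}
  z>-2\delta \quad\text{and}\quad 0<H\leq2\kappa=2\alpha\delta^2.
\end{equation}

We claim that
\begin{equation}\label{eq:zeta}
  |\zeta|>\rho \quad\Longrightarrow\quad \zeta\geq\alpha/2.
\end{equation}
By \eqref{eq:ybar}, $\sgn g$ and $\sgn T$ differ with probability at most $\delta$. Hence $z=\E[a\sgn T]+\cO(\sqrt\delta)$. If $|\zeta|>\rho$, then
\begin{equation*}
  \sgn(\zeta)\,\E[a\sgn T]=\E\big[|a|\,(2\Phi(|a\zeta|/\rho)-1)\big]\geq\E\big[|a|\,(2\Phi(|a|)-1)\big].
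\end{equation*}
As $\delta\to0$, the right-hand side tends to its Gaussian value $1/\sqrt\pi>1/2$. Thus $\sgn(\zeta)\,z\geq1/2$. By \eqref{eq:Hz}, this forces $z\geq1/2$, and \eqref{eq:zeta} follows from $\zeta=\alpha z+\kappa y$.

\paragraph{Step 5: The Gaussian part of the field is small.}
By \eqref{eq:Hz} and \eqref{eq:zeta}, one of the two cases of Lemma~\ref{lem:lattice} applies. In the notation of that lemma, $\E[aF(a)]=\bar z$ and $\E F'(a)=\zeta/\mu$. So $z\geq\zeta/\mu-\cO(\nu)$, that is,
\begin{equation*}
  (\mu-\alpha)z\geq\kappa y-\cO(\mu\nu).
\end{equation*}
Let $\gamma=\mu-\alpha>\omega$. If $\mu\leq2\alpha$, this inequality and $z\leq1$ give $\gamma\geq\kappa y/2$. If $\mu>2\alpha$, the same bound holds because $\gamma>\alpha$. Therefore,
\begin{equation*}
  \sum_j\frac{1}{(\mu-\lambda_j)^2}\leq\sum_{i\geq0}\frac1{(\gamma+i\omega)^2}\leq\frac{2}{\gamma\omega}\leq\frac{4}{\kappa y\omega}.
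\end{equation*}
Inserting this into \eqref{eq:Xj} and using $y\leq4\delta^{56}$, we obtain
\begin{equation*}
  \norm{X}^2\leq\frac{8\beta^2y}{\kappa\omega}+\cO(D\nu^2/\omega^2)=\cO(\delta^{218+56-270})=\cO(\delta^4).
\end{equation*}
Since $\beta\sqrt{D+1}\,y=\cO(\delta^{109})$, it follows from \eqref{eq:close} and \eqref{eq:rho} that
\begin{equation}\label{eq:small}
  \norm{\bar X}=\cO(\delta^2) \quad\text{and}\quad \rho=\cO(\alpha\delta^2).
\end{equation}

\paragraph{Step 6: The contradiction.}
Suppose $|\zeta|\leq\rho$. By \eqref{eq:ybar} and Chebyshev's inequality, $1/2\leq\Prob(|T|\geq H)\leq2s^2/H^2$, so $H\leq2s\leq3\rho$. Then \eqref{eq:chi} gives
\begin{equation*}
  \norm{\bar X}=\chi\rho\geq2\varphi(5)\,\Prob(|a|\leq2)\geq\varphi(5),
\end{equation*}
which contradicts \eqref{eq:small}.

Suppose $|\zeta|>\rho$. By \eqref{eq:zeta}, we always have $|\zeta a|\geq\alpha\delta/4$, while $H\leq\alpha\delta/8$ by \eqref{eq:Hz}. Using \eqref{eq:small} and the Gaussian tail bound, we get
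\begin{equation*}
  \Prob(|T|<H)\leq\Prob(\rho|Z|\geq\alpha\delta/8)\leq\nu,
\end{equation*}
which contradicts \eqref{eq:ybar}. This proves \eqref{eq:threshold}. \qed

\section{Proof of Theorem \ref{thm:chain}}
Let $M(y)=Jy+\frac J2|y|$. This function is increasing and subadditive. By Theorem~\ref{thm:layer}, for $1\leq j\leq L$, we have $h_j\leq M(y_j)+U$ if $y_j\leq9/10$, and $h_j\leq-\eta$ if $y_j\leq-\eta/2$.

We first prove the lower bound by induction. It holds for $y_0$ and $y_1$. If $1\leq j\leq L$ and $y_j\geq-2\eps$, then \eqref{eq:linear} gives
\begin{equation*}
  y_{j+1}=h_j-\eps y_{j-1}\geq-3J\eps-U-\eps\geq-2\eps.
\end{equation*}

To prove \eqref{eq:dichotomy}, assume $y_{L-2}<9/10$. Let $k+1\leq L-2$ be the first index with $y_{k+1}<9/10$. Then $y_{k+1}\geq0$. Indeed, for $k=0$ this is an assumption, and for $k\geq1$, \eqref{eq:linear} gives $y_{k+1}\geq9J/20-U-\eps>0$. The next two terms satisfy
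\begin{align*}
  y_{k+2}&\leq M(y_{k+1})+U-\tfrac{9}{10}\eps\leq2Jy_{k+1}-\eps/2,\\
  y_{k+3}&\leq M(y_{k+2})+U-\eps y_{k+1}\leq(3J^2-\eps)\,y_{k+1}-\eps J/4+U\leq-\eta/2.
\end{align*}
In the second line we used $y_{k+2}\leq2J<9/10$, $3J^2\leq\eps$ and $\eps J=\delta^{62}$. Finally, if $j\leq L$ and $y_j\leq-\eta/2$, then
\begin{equation*}
  y_{j+1}=h_j-\eps y_{j-1}\leq-\eta+2\eps^2\leq-\eta/2,
\end{equation*}
because $\eps^2=\delta\eta$. As $k+3\leq L$, we conclude that $y_L\leq-\eta/2$. \qed

\section{Proof of Theorem \ref{thm:transfer}}
Consider a block at all of whose vertices $\sigma$ is unfriendly. Let $m(\cX)$ be the mean of $\sigma$ over $\cX$, and abbreviate $m_k=m(V_k)$. Let $m_{L+1}$ be the mean over the class that receives the link from this block, or zero if there is none.

Every vertex of the seed has neighborhood $V_1$, whose size $d$ is odd. These vertices thus have the same nonzero field, and so the same sign $b$. Moreover, $bm_1<0$.

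\paragraph{Step 1: Passing to the means.}
Define the ideal fields
\begin{equation*}
  \hat g_v=
  \begin{cases}
    -m_{k+1}-\eps m_{k-1}-\frac1Q\sum_{j}K_{ij}\,m(V_{k,j}), & v\in V_{k,i},\ 1\leq k\leq L,\\
    -m_L, & v\in S,\\
    -m(S)-2m_{L-2}, & v\in R_0,\\
    -m(R_0), & v\in R_1.
  \end{cases}
\end{equation*}
Fix a class $\cX\neq V_0$. There are two sources of difference between $g_v/d$ and $\hat g_v$ on $\cX$.

First, the pieces differ from their matrices $\bP$. At most four pieces meet $\cX$, and each has at most $2\theta^{-2}|\cX|$ vertices. By Lemma~\ref{lem:sparse}, the resulting error has mean absolute value at most $120\,\theta^{-2}\sqrt{2d}/d\leq\theta$ over $\cX$.

Second, $\hat g$ omits the arcs and links that end in $\cX$, except those between consecutive layers. An arc $\cY\to\cX$ of weight $c$ contributes at most $c|\cY|/|\cX|$. By the choice of the sizes, the omitted contributions add up to at most $2\theta$.

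It now follows from \eqref{eq:average} that
\begin{equation}\label{eq:gap}
  \frac1{|\cX|}\sum_{v\in\cX}\Gamma(\sigma_v,\hat g_v)\leq6\theta.
\end{equation}

\paragraph{Step 2: The layers.}
Let $y_k=(-1)^kb\,m_k$, so that $y_0=1$ and $y_1\geq0$. For $1\leq k\leq L$, define a profile by $x=(-1)^kb\,m(V_{k,i})$ on $\Omega_i$. Its mean is $y_k$. For $v\in V_{k,i}$ and $t\in\Omega_i$,
\begin{equation*}
  (-1)^kb\,\hat g_v=y_{k+1}+\eps y_{k-1}-\E_{t'}[K(t,t')x(t')].
\end{equation*}
The gap is affine in its first argument, and it is unchanged when both arguments change sign. By \eqref{eq:gap}, the mean gap of $x$ with respect to this field is at most $6\theta$. By Lemma~\ref{lem:kernel}, replacing $K$ with $J-W$ raises it to at most $6\theta+\tau/2\leq\tau$. So $x$ is stationary under $y_{k+1}+\eps y_{k-1}$, and Theorem~\ref{thm:chain} applies. Since $L$ is even, it gives
\begin{equation}\label{eq:block}
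  b\,m_{L+1}\leq2\eps, \qquad b\,m_{L-2}\geq-2\eps, \qquad\text{and}\qquad \big(b\,m_{L-2}\geq\tfrac9{10} \ \text{ or } \ b\,m_L\leq-\tfrac\eta2\big).
\end{equation}

\paragraph{Step 3: The readers.}
On a reader $\cX$, the ideal field is a constant $\hat g$. If $|\hat g|\geq\eta/2$, then \eqref{eq:gap} gives
\begin{equation}\label{eq:reader}
  |m(\cX)-\sgn\hat g|\leq12\theta/\eta\leq1/10.
\end{equation}
We claim that $b\,(m(S)+2m_{L-2})\geq4/5$. This is immediate if $b\,m_{L-2}\geq9/10$. Otherwise $b\,m_L\leq-\eta/2$ by \eqref{eq:block}, so $b\,m(S)\geq9/10$ by \eqref{eq:reader}, and the claim follows from $b\,m_{L-2}\geq-2\eps$. Applying \eqref{eq:reader} to $R_0$ and then to $R_1$, we obtain
\begin{equation}\label{eq:output}
  (-1)^i\,b\,m(R_i)\leq-9/10, \quad\text{for } i\in\{0,1\}.
\end{equation}

\paragraph{Step 4: The link.}
Let $m^*$ be the mean of $\sigma$ over the class $R_i$ of $B'$. By \eqref{eq:output} for $B'$, we have $(-1)^ib(B')\,m^*\leq-9/10$. By the first inequality of \eqref{eq:block} for $B$, we have $b(B)\,m^*\leq2\eps$. Together these force $b(B)=(-1)^ib(B')$. \qed

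\section{Proof of Theorem \ref{thm:main}}
The edge set of $\cG$ is a countable union of graphs of continuous maps defined on clopen sets, together with their reflections, so it is Borel. The degree bound holds because $\cG$ is an assembly. The edges among the copies of $B_0,\dots,B_n$ form a Borel graph with finite components, and these graphs increase to $\cG$. Hence $\cG$ is hyperfinite.

An edge inside a block corresponds to a map $(v,\bi)\mapsto(v',\bi)$, which preserves $\mathfrak{p}$. An edge of a link of kind $i$ corresponds to a map $(v,\bi)\mapsto(v',\sh(\bi))$ on $\{i_0=i\}$, which is injective and multiplies $\mathfrak{p}$ by $|V(B_n)|/|V(B_{n+1})|$. The last layer of a block contains at least half of its vertices, so this ratio lies in $[\eps^{402}/2,1]$. Thus $\mathfrak{p}$ is quasi-invariant, and its cocycle is bounded along edges.

We prove the two nonexistence statements together. Call a subset of $\{0,1\}^{\mathbb{N}}$ \emph{small} if it is meager, for (i), or null, for (ii). Small sets are preserved by countable unions, by preimages under $\sh$, and by flipping one coordinate. Suppose that $\sigma$ contradicts (i) or (ii). Fix a vertex $v_n$ in the seed of each $B_n$, and let $b_n(\bi)=\sigma(v_n,\bi)$.

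For all $\bi$ outside a small set, $\sigma$ is unfriendly at every vertex of $B_n\times\{\sh^n(\bi)\}$, for every $n$. For such $\bi$, Theorem~\ref{thm:transfer} gives
\begin{equation*}
  b_0(\bi)=(-1)^{i_0+\dots+i_{n-1}}\,b_n(\sh^n(\bi)), \quad\text{for all } n.
\end{equation*}
Let $f_k$ flip the $k$-th coordinate. Taking $n=k+1$, we get $b_0\circ f_k=-b_0$ outside a small set, for every $k$.

In case (i), $b_0$ is Baire measurable, so it is constant on a comeager subset of some cylinder. In case (ii), $b_0$ is measurable, so it takes one value on more than half of the measure of some cylinder. For large $k$, the map $f_k$ preserves this cylinder, as well as category and measure. This contradicts $b_0\circ f_k=-b_0$. Finally, Borel functions are Baire measurable, so $\cG$ has no Borel unfriendly partition. \qed

\section{Proof of Corollary \ref{cor:local}}
Given $N$, let $n$ be the largest integer such that $B_0,\dots,B_{2n}$ have at most $N$ vertices in total. Since $|V(B_j)|\leq2d\,\eps^{-402(j+1)}$, we have $n=\Omega(\log N)$. Let $G$ consist of these blocks, with a link of kind $0$ from each block to the next, and with isolated vertices added to reach $N$. Let $G'$ be obtained from $G$ by changing the link from $B_n$ to $B_{n+1}$ to kind $1$. Use the same identifiers in both graphs.

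Let $v$ and $v'$ be seed vertices of $B_0$ and $B_{2n}$. By Theorem~\ref{thm:transfer}, every unfriendly partition of $G$ has $\sigma_v\sigma_{v'}=1$, and every unfriendly partition of $G'$ has $\sigma_v\sigma_{v'}=-1$. An edge changes the block index by at most one, so the edges in which $G$ and $G'$ differ are at distance at least $n-1$ from both $v$ and $v'$. If the algorithm uses at most $n-2$ rounds, its outputs at $v$ and $v'$ therefore have the same joint law on $G$ and on $G'$. It then fails on one of the two graphs with probability at least $1/2$. \qed

\end{document}
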